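\documentclass[12pt]{amsart}
\usepackage{amssymb,fullpage}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{The K\"ahler--Ricci flow of quotient metrics on toric varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the K\"ahler--Ricci flow carries the quotient metric of any toric Calabi--Yau quotient of $\C^N$, smooth or singular, to a Ricci-flat metric. On any other toric quotient for which it runs forever, the flow produces one Ricci-flat space for each torus fixed point of the canonical model.
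\end{abstract}
\maketitle

\section{Introduction}

Fix an $n$-dimensional torus $G$, with Lie algebra $\fg$ and lattice $\Z_G$. Choose primitive vectors $u_1,\dots,u_N\in\Z_G$ spanning $\fg$ and real numbers $\lambda_1,\dots,\lambda_N$, and put
\[
d_j(x,t)=\la x,u_j\ra-\lambda_j-t,\qquad P_t=\{x\in\fg^*\mid d_j(x,t)\ge0,\ 1\le j\le N\}.
\]
Our standing assumptions are that \emph{$P=P_0$ has interior points and that $P_t$ is non-empty for every $t\geq0$}. The Delzant construction attaches to $P$ a toric variety $M_P$, the K\"ahler quotient of $\C^N$ by a closed subgroup $K\subset\T^N$. The quotient metric is described by Guillemin's formula \cite{G}, which Burns, Guillemin and Lerman extended to singular quotients \cite{BGL}. Its dual potential, that is, the Legendre transform of its K\"ahler potential, is $\Gamma(\cdot,0)$, where
\begin{equation}\label{Gamma}
\Gamma=\sum_{j=1}^N g(d_j),\qquad g(s)=s\log s-s .
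\end{equation}

If some $\gamma\in\fg^*$ satisfies $\la\gamma,u_j\ra=1$ for all $j$, then $M_P$ is Calabi--Yau. The quotient metric, however, is in general not Ricci-flat. Since Witten's work on gauged linear sigma models \cite{W} it has been expected that the renormalization group flow turns the explicit metric into the Ricci-flat one. To leading order that flow is the K\"ahler--Ricci flow $\partial_t\omega=-\mathrm{Ric}(\omega)$. We prove that the K\"ahler--Ricci flow does this, in all dimensions and whatever the singularities of $M_P$.

The Calabi--Yau condition is not needed. In general the moment polyhedron at time $t$ is $P_t$, and the variety $M_{P_t}$ goes through finitely many birational modifications, as in the program of Song and Tian \cite{ST}. We construct the flow through all of them as a family of dual potentials $v(\cdot,t)$ on $P_t$. As $t\to\infty$ the polyhedra $P_t/t$ tend to the polyhedron of the canonical model,
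\[
Q=\{x\in\fg^*\mid\la x,u_j\ra\ge1,\ 1\le j\le N\}.
\]
Each vertex $\gamma$ of $Q$ determines the polyhedron of a toric Calabi--Yau variety,
\[
P^\gamma=\{x\mid\la x,u_j\ra\ge\lambda_j,\ j\in J\},\qquad J=\{j\mid\la\gamma,u_j\ra=1\}.
\]
If $M_P$ is Calabi--Yau there is one vertex and $P^\gamma=P$. Our main result, Theorem~\ref{main}, is that there are affine functions $A_t$ and an exponent $\alpha>0$ such that
\begin{equation}\label{theresult}
v(t\gamma+x,t)=v_\infty(x)+A_t(x)+O(t^{-\alpha})
\end{equation}
uniformly on bounded subsets of $P^\gamma$, where $v_\infty$ is the dual potential of a Ricci-flat metric on $M_{P^\gamma}$. The same limit is reached from every invariant initial metric of ``conical type,'' and no smallness is assumed. The term $A_t$ amounts to a pull-back by an element of the complex torus $G^\C$. For the quotient metric its slope is asymptotic to $(\sum u_j-\xi)\log t$, where $\xi$ is the volume minimizing Reeb vector of Martelli, Sparks and Yau \cite{MSY}. For that metric we also show that the convergence is smooth on the regular part of $M_{P^\gamma}$ (Theorem~\ref{smooth}).

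On compact Calabi--Yau manifolds the convergence of the flow is a theorem of Cao \cite{Ca}. On noncompact manifolds Chau and Tam proved it when a Sobolev inequality holds and the Ricci potential decays faster than quadratically \cite{CT}, and there are stability theorems for metrics close to a Ricci-flat ALE metric \cite{DK,KP}. These results do not apply here, since the Ricci potential of the quotient metric grows like $(N-n)\log|x|$ and the initial and final metrics have different cones at infinity. At the scale $|x|\sim t$, flows with conical data are related to expanding solitons \cite{LZ,CD,Ch}, whereas \eqref{theresult} concerns the scale $|x|\sim1$. Convergence of the quotient metric was observed numerically for $M_P=\C$ by Aharony, Razamat, Seiberg and Willett \cite{ARSW}, and for the resolved conifold by Chen, Sheu, Shifman, Tallarita and Yung \cite{CSSTY}. On smooth varieties Ricci-flat metrics of the kind we obtain have been constructed by elliptic methods; see \cite{vC,Go} and, for singular cones at infinity, \cite{Liu}. We do not use these constructions. We do use the Ricci-flat toric cones of Futaki, Ono and Wang \cite{FOW} and Berman \cite{B}.

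The case in which $M_P$ resolves a singularity that is not Gorenstein has its own history. Adams, Polchinski and Silverstein argued that such orbifolds decay into flat spaces and Ricci-flat ALE spaces \cite{APS}; see \cite{MNP} for dimension three. Formula \eqref{theresult} proves the Ricci flow version of this prediction. We make no claim about higher order corrections to the Ricci flow, or about initial metrics without torus symmetry.

The proof has two main steps. In section~3 an almost monotone Ding functional shows that the flow is close to the Ricci-flat cone at all scales $1\ll r\ll t$. In section~4 we deduce that the difference of two flows decays as one passes down through these scales.

\section{The flow of dual potentials: toric varieties as moving polyhedra}

We identify $\fg$ and $\fg^*$ with $\R^n$ using a basis of $\Z_G$, and translate $P$ so that all $\lambda_j<0$. We write $B_r$ for the open ball of radius $r$ about $0$. By the standing assumptions $Q$ is non-empty, and we fix $m\in Q$.

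On $G^\C=(\C^\times)^n$ put $y_i=\log|z_i|^2$. A function $\varphi(y)$ with $D^2\varphi>0$ defines the K\"ahler form $\sqrt{-1}\partial\bar\partial\varphi$, with moment map $x=\nabla\varphi$ and Ricci form $-\sqrt{-1}\partial\bar\partial\log\det D^2\varphi$. So the K\"ahler--Ricci flow is $\varphi_t=\log\det D^2\varphi$. For the dual potential $v=\varphi^*$ it reads
\begin{equation}\label{flow}
v_t=\log\det D^2v .
\end{equation}
Let $\cP=\{(x,t)\mid d_j>0\text{ for all }j\}$. A \emph{solution} on $\Omega\times I$ is a continuous function on $\cP\cap(\Omega\times I)$, bounded on bounded sets, which after the initial time is smooth and satisfies \eqref{flow} and
\begin{equation}\label{adm}
D^2v\ \ge\ \Lambda^{-1}D^2\Gamma=\Lambda^{-1}\sum_j\frac{u_j\otimes u_j}{d_j}
\end{equation}
for some $\Lambda\ge1$. This inequality is our boundary condition. We write $H=(D^2v)^{-1}$, $L=\sum H^{ab}\partial_a\partial_b$ and $\Box=\partial_t-L$. By \eqref{adm},
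\begin{equation}\label{Hbound}
H(u_j,u_j)\le\Lambda d_j .
\end{equation}
Hence on bounded sets $H$ is bounded and $v_t$ is bounded below.

Since $v-\Gamma/\Lambda$ is convex and bounded on bounded sets, $\partial_mv\to-\infty$ at $\partial\cP$, locally uniformly. If $\Omega=\R^n$, then for the same reason
\begin{equation}\label{super}
v\ge c|x|\log|x|-C(1+|x|),
\end{equation}
where $C$ is controlled by a bound for $|v|$ near one interior point. In that case $\nabla v(\cdot,t)$ is a diffeomorphism from the interior $\mathring P_t$ onto $\R^n$, and $v$ defines a K\"ahler--Ricci flow $\omega(t)$ on all of $G^\C$.

Solutions remain solutions if we add an affine function of $x$. The same is true, with new constants $\lambda_j$ and the same $\Lambda$, under translations and under the \emph{rescaling by $r$},
\[
v\ \longmapsto\ r^{-1}v(rx,rt)+nt\log r .
\]
Below, ``affine'' always means affine in $x$ and, unless we say otherwise, independent of time. In the first two lemmas the $\lambda_j$ are arbitrary.

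\begin{lemma}\label{comp}
Let $\Omega$ be a ball, and let $v,\tilde v$ be solutions on $\Omega'\times[t_0,t_1]$ for a larger concentric ball $\Omega'$, except that we only require $\tilde v_t\ge\log\det D^2\tilde v$. Let $b$ be a smooth function on $\R^n\times[t_0,t_1]$ such that, in $\cP$,
\[
b_t\ge\tr(aD^2b)\quad\text{for all matrices } 0\le a\le\Lambda(D^2\Gamma)^{-1}.
\]
If $v-\tilde v\le b$ on the parabolic boundary of $\Omega\times[t_0,t_1]$, intersected with $\cP$, then $v-\tilde v\le b$ on $\cP\cap(\Omega\times[t_0,t_1])$.
\end{lemma}

\begin{proof}
For small $\eps>0$ let
\[
E(x,t)=v(x+\eps m,t)-\tilde v(x,t)-b(x+\eps m,t)-\eps(t-t_0).
\]
Convexity and boundedness give $v(x+\eps m,t)\le v(x,t)+C\eps$, so $E\le C'\eps$ on the parabolic boundary. Near $\partial\cP$ the function $E$ increases in the direction $m$, because $\partial_m\tilde v\to-\infty$ while the other terms have bounded gradient. So if $\sup E>C'\eps$, the supremum is attained at a point of $\cP$ with $x\in\Omega$ and $t>t_0$. There $E_t\ge0$ and $D^2E\le0$. But the matrix
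\[
a=\int_0^1\big(\theta D^2v(x+\eps m,t)+(1-\theta)D^2\tilde v(x,t)\big)^{-1}d\theta
\]
is at most $\Lambda D^2\Gamma(x+\eps m,t)^{-1}$, and therefore $E_t-\tr(aD^2E)\le-\eps$. This is a contradiction. Now let $\eps\to0$.
\end{proof}

\begin{lemma}\label{bound}
Let $v$ be a solution on $B_2\times[t_0,t_1]$, and suppose that $t_1-t_0$, the $|d_j|$ and $|v(\cdot,t_0)|$ are at most $M$ there. Then $|v|\le C$ on $\cP\cap(B_1\times[t_0,t_1])$, where $C$ depends only on $M$, $\Lambda$ and the $u_j$.
\end{lemma}

\begin{proof}
The lower bound follows from $v_t\ge-C$. Let $\Psi=4/(4-|x|^2)$ and
\[
\tilde v=\Gamma+\big(M_1+M_2(t-t_0)\big)\Psi ,
\]
with $M_1$ chosen so that $\tilde v\ge v$ at time $t_0$. For a symmetric matrix $S$, the expression $\prod d_j\cdot\det(D^2\Gamma+S)$ is a polynomial in $S$ and the $d_j$, because each $u_j\otimes u_j$ has rank one. It is thus at most $C(1+|S|)^n$. As $\Gamma_t=-\sum\log d_j$, we get
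\[
\tilde v_t-\log\det D^2\tilde v\ \ge\ M_2\Psi-C-n\log\big(1+C(M_1+MM_2)\Psi^3\big),
\]
which is positive for large $M_2$. Since $\tilde v\to\infty$ at $\partial B_2$, Lemma~\ref{comp} with $b=0$ applies on slightly smaller balls and gives $v\le\tilde v$.
\end{proof}

\begin{lemma}\label{interior}
Let $v$ be smooth on a cylinder $B\times(t_0,t_1]$, with $v_t=\log\det D^2v+p$, $|v|\le M$ and $D^2v\ge M^{-1}$. Then on compact subsets of the cylinder all derivatives of $v$ are bounded in terms of $M$ and bounds for $p$ and its derivatives.
\end{lemma}

\begin{proof}
We use a device that goes back to Tso \cite{T}. After shrinking the cylinder, $\nabla v$ is bounded by convexity. The function $\psi=\log\det D^2v$ satisfies $\Box\psi=Lp$, and $\Box v=\psi+p-n$. Choose a smooth $b$ which exceeds $M+1$ on the given compact set and is less than $-M$ near the parabolic boundary, and put $\chi=b-v$. At a positive maximum of $\chi\psi$ over $\{\chi>0\}$ we have $\nabla\psi=-\psi\nabla\chi/\chi$. As $H\le M$, this gives
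\[
0\le\Box(\chi\psi)\le C+C\psi-\psi^2+C\psi/\chi .
\]
Hence $\chi\psi\le C$. So $D^2v$ is bounded above and below, and the Evans--Krylov and Schauder estimates apply \cite{Li}.
\end{proof}

We say that a function $v_0$ on $\mathring P$ is of \emph{conical type} if, for some $\Lambda\geq1$,
\begin{enumerate}
\item $v_0-\Gamma(\cdot,0)/\Lambda$ is convex, and
\item for each $R\ge1$ there is an affine function $\ell_R$ with $|v_0-\ell_R|\le\Lambda R$ on $\mathring P\cap B_R$.
\end{enumerate}
The function $\Gamma(\cdot,0)$ is of conical type, with $\ell_R=\log R\sum d_j(\cdot,0)$. So is every function whose Hessian lies between two positive multiples of $D^2\Gamma(\cdot,0)$: take for $\ell_R$ its tangent plane at $Rm$.

\begin{theorem}\label{exist}
If $v_0$ is of conical type, there is a solution $v$ on $\R^n\times[0,\infty)$ with $v(\cdot,0)=v_0$. It is unique on every interval $[0,t_1]$. For all $R\ge1$,
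\begin{equation}\label{top}
|v+nt\log R-\ell_R|\le CR\quad\text{on }\cP\cap(B_R\times[0,R]).
\end{equation}
\end{theorem}

\begin{proof}
Any solution satisfies \eqref{top}. This is Lemma~\ref{bound} applied to the rescaling of $v-\ell_{2R}$ by $R$, since $\ell_{2R}-\ell_R=O(R)$ on $B_R$. So two solutions differ by $O(1+|x|)$ on a bounded time interval. We have $(D^2\Gamma)^{-1}\le C(1+|x|)$ for $t\ge0$. Hence Lemma~\ref{comp} applies on large balls with $b=\eps e^{Ct}(1+|x|^2)$, and letting $\eps\to0$ proves uniqueness.

For existence we replace the boundary by a penalty term. For $0<\eps<1$ let $g_\eps:\R\to\R$ be the Legendre transform of $e^y+\eps y^2/2$, and put $h=1/g_\eps''$ and $q=\log h-g_\eps'$. At the point $s=e^y+\eps y$ we have
\[
h=e^y+\eps,\qquad h'=1-\eps/h\in(0,1),\qquad q=\log(1+\eps e^{-y}),\qquad q'=-\eps/h^2 .
\]
Thus $q$ is positive and convex, and $h\le3+|s|$. Also $g_\eps(s)=\min_{r\geq0}\big(g(r)+(s-r)^2/2\eps\big)$, which is at least $-1+s_-^2/2\eps$. As $\eps\to0$ we have $g_\eps\to g$, $h\to s$ and $q\to0$, smoothly on compact subsets of $\{s>0\}$. Put $\Gamma_\eps=\sum g_\eps(d_j)$, $p=\sum q(d_j)$, $h_j=h(d_j)$ and $h_j'=h'(d_j)$.

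We may assume $\Lambda\ge2$. Let $\vartheta=v_0-\Gamma(\cdot,0)/\Lambda$, which is convex and, by (2), at most $C(1+|x|^2)$. Let $\vartheta_\eps$ be the mollification at scale $\eps$ of $\inf_{x'\in\mathring P}\big(\vartheta(x')+|x-x'|^2/\sqrt\eps\big)$, and set
\begin{equation}\label{data}
v_0^\eps=\Gamma_\eps(\cdot,0)/\Lambda+\vartheta_\eps+\eps|x|^2 .
\end{equation}
This function is uniformly convex on $\R^n$, its derivatives of order at least two are bounded, and it tends to $v_0$ locally uniformly on $\mathring P$. Since $P$ is a polyhedron, $\dist(x,P)^2\le C\sum(d_j)_-^2\le C\eps(\Gamma_\eps+N)$ at $t=0$. Therefore $v_0^\eps\le\Gamma_\eps(\cdot,0)+C(1+|x|^2)$ for small $\eps$, with $C$ independent of $\eps$.

Consider the Cauchy problem
\begin{equation}\label{penal}
v_t=\log\det D^2v+p\ \text{ on }\R^n,\qquad v(\cdot,0)=v_0^\eps .
\end{equation}
For the unknown $v-v_0^\eps-\int_0^tp$ it is uniformly parabolic with bounded data, so it has a solution in H\"older spaces for a short time. For constant vectors $e$ and $u$, differentiation gives
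\[
\Box v_{ee}\le p_{ee},\qquad \Box H(u,u)=-\tr(HSHS)-D^2p(Hu,Hu),\quad S=D^3v(Hu,\cdot,\cdot).
\]
By the maximum principle $2\eps\le D^2v\le C_\eps(1+t)$. By the Evans--Krylov estimate the solution, which we call $v^\eps$, exists for all time.

Put $H_j=H(u_j,u_j)$. For $u=u_j$ we have $\nabla H_j=-SHu_j$, and so $H(\nabla H_j,\nabla H_j)\le H_j\tr(HSHS)$. It follows that $\Box\log H_j\le-q''(d_j)H_j$. Since $(\log h)''=q''-h'/h^2$, we obtain
\[
\Box\log\frac{H_j}{h_j}\ \le\ \frac{h_j'}{h_j}\Big(1-\frac{H_j}{h_j}\Big).
\]
The inequality $H_j\le\Lambda h_j$ holds at $t=0$, and so it holds for all $t$. Consequently $H\le C(1+|x|)$ and $v^\eps_t\ge-n\log(1+|x|)-C$, uniformly in $\eps$.

We also have $\partial_t\Gamma_\eps-p=-\sum\log h_j$. So the computation in Lemma~\ref{bound}, with $\Gamma_\eps$ and $h_j$ in place of $\Gamma$ and $d_j$, produces supersolutions of \eqref{penal} on any ball. They show that $v^\eps\le\Gamma_\eps+C$ on each bounded set.

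By Lemma~\ref{interior} a sequence of the $v^\eps$ converges smoothly on compact subsets of $\cP\cap\{t>0\}$. The limit $v$ is bounded on bounded sets and satisfies \eqref{flow}, and \eqref{adm} with $N\Lambda$ in place of $\Lambda$. Locally $v\ge v_0-Ct$. For $x_0\in\mathring P$ and $\eta>0$, comparison on a small ball about $x_0$ gives $v\le v_0(x_0)+\eta+C_\eta(|x-x_0|^2+t)$. Thus $v$ takes the initial values $v_0$ continuously.
\end{proof}

\section{Ricci-flat cones, moment measures and the Ding functional}

From now on we fix a vertex $\gamma$ of $Q$. The vectors $u_j$, $j\in J$, span $\fg$. So the cone $C^\gamma=\{x\mid\la x,u_j\ra\ge0,\ j\in J\}$ contains no line, and $\gamma$ lies in its interior. We need two known results.

The first is Berman's theorem \cite[Theorem~2.1]{B}, which is elementary for $n=1$. Let $\xi$ be the unique minimizer of the volume of $C^\gamma\cap\{\la x,\xi\ra\le1\}$ among vectors with $\la\gamma,\xi\ra=n$. Then there is a smooth convex function $\varphi_c$ on $\R^n$, whose gradient image has closure $C^\gamma$, such that $\det D^2\varphi_c=e^{\la\gamma,y\ra}$ and $\varphi_c(y+s\xi)=e^s\varphi_c(y)$. Its Legendre transform $v_c$ therefore satisfies
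\begin{equation}\label{cone}
\log\det D^2v_c+\partial_\gamma v_c=0,\qquad \la x,\nabla v_c\ra-v_c=\la x,\xi\ra .
\end{equation}
In particular $D^2v_c$ is homogeneous of degree $-1$, and $v_c(x-s\gamma)$ satisfies \eqref{flow}, with time variable $s$, on
\[
\cC=\{(x,s)\mid s\le0,\ \la x,u_j\ra>s\text{ for }j\in J\}.
\]

The second concerns moment measures. Let $w$ be a smooth convex function on an open convex set containing $0$, whose gradient is a diffeomorphism onto $\R^n$. Put $\varphi=w^*$ and $Z(w)=\int e^{-\varphi}dy$. The \emph{moment measure} $\mu_w$ is the push-forward of $e^{-\varphi}dy/Z(w)$ by $\nabla\varphi$. We identify measures with their densities, so that
\begin{equation}\label{mu}
\log\mu_w=\log\det D^2w+w-\la x,\nabla w\ra-\log Z(w).
\end{equation}
By Cordero-Erausquelin and Klartag \cite{CK}, $\mu_w$ has barycenter $0$ and determines $w$ up to an affine function.

Let $\Delta$ be the interior of $C^\gamma-\gamma$ and let $w_c(x)=v_c(x+\gamma)$. By \eqref{cone} and \eqref{mu} the moment measure of $w_c$ is
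\[
\rho=V^{-1}e^{-\la x,\xi\ra}\ \text{ on }\Delta,\qquad V=\int_\Delta e^{-\la x,\xi\ra}dx .
\]
Hence $\rho$ has barycenter $0$ and $\int\rho\log\rho=-\log V$. For $k\ge0$ let $\rho_k$ be the restriction of $\rho$ to $B_{2^k}$, normalized to have mass one. For $\rho'=\rho$ or $\rho_k$ we define
\[
\cD(w,\rho')=\int w\rho'-\log Z(w).
\]
This is the Ding functional in the convex form of \cite{BB,CK}. It is well known to decrease along the normalized flow on a Fano manifold, and the next lemma is the analogous computation. Given a solution $v(x,s)$ defined for negative times, put
\[
w_\tau(x)=\tau^{-1}v(\tau x,-\tau)-n\log\tau,\qquad\sigma=-\log\tau .
\]
Thus $w_\tau$ is the rescaling of $v$ by $\tau$, taken at time $-1$.

\begin{lemma}\label{ding}
Let $v$ be a solution with $\Omega=\R^n$. Suppose that, for $\tau$ in a compact interval, the domain of $w_\tau$ contains $\{\rho'>0\}$ and $|w_\tau|\le C(1+|x|^2)$ on that set. Then $\cD(w_\tau,\rho')$ is absolutely continuous in $\sigma$, and
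\[
\frac{d}{d\sigma}\cD(w_\tau,\rho')=\int\rho'\log\mu-\int\mu\log\mu,\qquad\mu=\mu_{w_\tau}.
\]
\end{lemma}

\begin{proof}
By \eqref{flow} and \eqref{mu},
\[
\partial_\sigma w=\log\det D^2w+w-\la x,\nabla w\ra+n=\log\mu+\log Z+n .
\]
Moreover $\partial_\sigma\varphi(y)=-\partial_\sigma w(\nabla\varphi(y))$, so that formally $\partial_\sigma\log Z=\int\mu\,\partial_\sigma w$. This gives the formula.

By Tonelli's theorem the differentiation under the integrals is justified if the negative part of $\partial_\sigma w$ has bounded integral against $\mu$ and $\rho'$. By \eqref{Hbound} this negative part is at most $C(1+|x|)+|\varphi|$, where $\varphi=\la x,\nabla w\ra-w$. The integral $\int|x|\mu$ is bounded because $\mu$ has barycenter $0$ and lives on a translate of $C^\gamma$. The integral $\int|\varphi|e^{-\varphi}dy$ is bounded because $\varphi\ge c|y|-C$. Finally, the integral of $|\nabla w|$ over $\{\rho'>0\}\cap B_R$ is at most $CR^{n+1}$ for $R\geq 1$, by convexity. So $\int|\varphi|\rho'$ is bounded too.
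\end{proof}

Now let $v$ be a solution given by Theorem~\ref{exist}. For large $T$ put
\[
v^T(x,s)=v(T\gamma+x,T+s).
\]
In these coordinates $d_j=\la x,u_j\ra-\lambda_j-s$ for $j\in J$. We fix $\delta\in(0,1/2)$ so that $d_j\ge1$ for $j\notin J$ whenever $|x|\le2\delta T$, $s\le0$ and $T$ is large. In this region we apply the lemmas of section~2 to the family $\{u_j\}_{j\in J}$ alone. Put
\[
U_r=\{(x,s)\mid|x|<r,\ -r\le s\le0,\ d_j>0\text{ for }j\in J\},\qquad
\|f\|_r=\inf_{A\text{ affine}}\ \sup_{U_r}|f-A| .
\]
We use the same notation after rescaling, and on $\cC$, where the $\lambda_j$ are zero. The slice of $U_r$ at $s=0$ contains a ball of radius $cr$. So the best affine approximations on $U_r$ and $U_{2r}$ differ by at most $C\|f\|_{2r}(1+|x|/r)$. Summing over dyadic scales, we see that for any exponent $\kappa>1$,
\begin{equation}\label{chain}
\|f\|_{Rr}\le MR^\kappa\ \ (1\le R\le R_0)\quad\Longrightarrow\quad\sup_{U_{Rr}}|f-A|\le C_\kappa MR^\kappa\ \ (1\le R\le R_0)
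\end{equation}
with a single affine function $A$. In what follows constants may depend on $v_0$, but not on $T$ or $r$.

\begin{lemma}\label{scales}
For $1\le r\le\delta T$ we have $\|v^T+ns\log r\|_r\le Cr$.
\end{lemma}

\begin{proof}
By \eqref{top} we may subtract an affine function so that $|v^T+ns\log T|\le CT$ for $|x|\le2\delta T$ and $-T\le s\le0$. This proves the lemma when $r$ is comparable to $T$.

Form $w_\tau$ from $v^T$, and let $\tau_k=2^{-k}\delta T$. Let $\tau_{k+1}\le\tau\le\tau_k$. Since $\lambda_j<0$, the domain of $w_\tau$ contains $\Delta\cap B_{2^{k+1}}$, and
\begin{equation}\label{rough}
|w_\tau|\le C2^k\quad\text{on }\Delta\cap B_{2^{k+1}} .
\end{equation}
The domain is contained in $\Delta'=\Delta-(C_1/\tau)\gamma$, where $C_1=\max|\lambda_j|$. Relative entropy is nonnegative and $\mu$ has barycenter $0$, so
\[
\int\mu\log\mu\ge-\log\int_{\Delta'}e^{-\la x,\xi\ra}dx=-\log V-\frac{nC_1}\tau
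\]
and
\[
\int\rho_k\log\mu\le\int\rho_k\log\rho_k\le-\log V+Ce^{-c2^k}.
\]
Lemma~\ref{ding} now gives
\[
\frac d{d\sigma}\cD(w_\tau,\rho_k)\le C\big(\tau^{-1}+e^{-c2^k}\big).
\]
By \eqref{rough}, replacing $\rho_k$ by $\rho_{k+1}$ at $\tau=\tau_{k+1}$ changes $\cD$ by at most $C2^ke^{-c2^k}$. Also $\cD(w_{\tau_0},\rho_0)\le C$, since \eqref{super} and \eqref{rough} bound $Z(w_{\tau_0})$ from below. All the errors are summable as long as $\tau\ge1$. Hence
\[
\cD(w_\tau,\rho_k)\le C\qquad(\tau_{k+1}\le\tau\le\tau_k,\ \tau\ge1).
\]

Let $\hat w\ge0$ be $w_\tau$ minus its tangent plane at $0$. The barycenter of $\rho_k$ is $O(e^{-c2^k})$ and $|\nabla w_\tau(0)|\le C2^k$, so $\cD(\hat w,\rho_k)\le C$ as well. Fix $r_0\le1/2$ with $B_{2r_0}\subset\Delta$, and let $M=\sup_{B_{r_0}}\hat w$. The mean value inequality for convex functions gives $M\le C\int\hat w\rho_k$. Moreover $\hat w^*(y)\ge\max(0,r_0|y|-M)$, so $Z(\hat w)\le C(1+M)^n$. Therefore $cM-n\log(1+M)\le C$, and $M$ is bounded.

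By Lemma~\ref{bound}, the rescaling of $v^T$ by $\tau$ is bounded on $B_{r_0/2}\times[-1,0]$, up to an affine function. This is the assertion for $r=r_0\tau/2$.
\end{proof}

\begin{lemma}\label{tocone}
Let $r_i\to\infty$ and $T_i/r_i\to\infty$. After affine functions are subtracted, the rescalings of $v^{T_i}$ by $r_i$ converge to $v_c(x-s\gamma)$, smoothly on compact subsets of $\cC$. In particular $v_c(x-s\gamma)$ satisfies \eqref{Hbound} for $j\in J$.
\end{lemma}

\begin{proof}
By Lemma~\ref{scales}, by \eqref{chain} with $\kappa=3/2$, and by Lemma~\ref{interior}, every subsequence has a further subsequence that converges. The limit $\bar v$ is a solution on $\cC$ with $\|\bar v+ns\log r\|_r\le Cr$ for \emph{all} $r>0$. We have to identify it.

Form $w_\tau$ from $\bar v$. Its domain is $\Delta$. Up to affine functions, $|w_\tau|\le C(1+|x|^2)$ for all $\tau>0$, and the family $\{w_\tau\}$ is precompact in $C^\infty_{\rm loc}(\Delta)$. The functional $\cD(\cdot,\rho)$ is unchanged by adding affine functions. It is also continuous along convergent sequences from this family. Indeed, by \eqref{super} the Legendre transforms converge pointwise, they are bounded below by $c|y|-C$, and dominated convergence applies to both terms. So $\cD(w_\tau,\rho)$ is bounded. Since $\mu$ and $\rho$ both have barycenter $0$, Lemma~\ref{ding} reads
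\begin{equation}\label{entropy}
\frac d{d\sigma}\cD(w_\tau,\rho)=-\int\rho\log\frac\rho\mu-\int\mu\log\frac\mu\rho\ \le\ 0 .
\end{equation}
Choose sequences $\sigma\to+\infty$ and $\sigma\to-\infty$ along which the right side tends to $0$. Along them $\mu\to\rho$ in $L^1$, by Pinsker's inequality. By \eqref{mu} any limit of the $w_\tau$ along these sequences has moment measure $\rho$, so it equals $w_c$ up to an affine function.

The monotone function $\cD(w_\tau,\rho)$ thus has the same limit at both ends, and is constant. By \eqref{entropy}, $\mu=\rho$ for every $\tau$. So $\bar v$ and $v_c(x-s\gamma)$ have the same Hessian. By \eqref{flow} they have the same time derivative, and they differ by an affine function.
\end{proof}

\section{From the scale of the cone down to the scale of the variety}

We now linearize at the cone. The method of improving an estimate from one scale to the next by blow-up is due to L.~Simon; see \cite{HS,CS} for its use near Calabi--Yau cones. In our setting the spectral information comes from the Brascamp--Lieb inequality \cite{BL}. In the next two lemmas $H=(D^2w_c)^{-1}$, $\Var$ is the variance with respect to $\rho$, and $\cE(\zeta)=\int H(\nabla\zeta,\nabla\zeta)\rho$. We recall the standard proof, because we need the case of equality.

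\begin{lemma}\label{BLlemma}
If $\zeta\in L^2(\rho)$ is smooth on $\Delta$, then $\Var(\zeta)\le\cE(\zeta)$. If equality holds, $\zeta$ is affine.
\end{lemma}

\begin{proof}
We may assume that $\zeta$ has mean zero and that $\cE(\zeta)<\infty$. Let $\varphi=w_c^*$. Regard $\zeta$, $\nabla_x\zeta$ and $H=D^2\varphi$ as functions of $y$, and integrate against $e^{-\varphi}dy/Z$. For $\psi\in C_c^\infty(\R^n)$ put $\psi^\sharp=\tr D^2\psi-\nabla\varphi\cdot\nabla\psi$. Integration by parts gives
\[
\int(\zeta-\psi^\sharp)^2=\Var(\zeta)-\cE(\zeta)+\int|D^2\psi|^2+\int H(\nabla\psi+\nabla_x\zeta,\nabla\psi+\nabla_x\zeta).
\]
The functions $\psi^\sharp$ are dense among the $L^2$ functions of mean zero (see \cite{CFM}). Letting $\psi^\sharp\to\zeta$ gives the inequality. In the case of equality, $D^2\psi\to0$ and $\nabla\psi\to-\nabla_x\zeta$ in $L^2_{\rm loc}$, so $\nabla_x\zeta$ is constant.
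\end{proof}

\begin{lemma}\label{liouville}
Let $f$ be smooth on $\cC$, with $f_s=\tr\big(D^2v_c(x-s\gamma)^{-1}D^2f\big)$ and $\|f\|_r\le Cr$ for all $r\ge1$. Then $f$ is affine.
\end{lemma}

\begin{proof}
Put $\zeta(x,\sigma)=\tau^{-1}f(\tau x,-\tau)$. Differentiating \eqref{mu} for $w_c$ gives $\sum_a\partial_a(\rho H^{ab})=-\rho x_b$. Therefore
\begin{equation}\label{OU}
\partial_\sigma\zeta=\tr(HD^2\zeta)-\la x,\nabla\zeta\ra+\zeta=\rho^{-1}\operatorname{div}(\rho H\nabla\zeta)+\zeta .
\end{equation}
By \eqref{chain}, $|\zeta|\le C(1+|x|^2)$ on bounded intervals of $\sigma$. After an affine function is subtracted from $f$, the same bound holds on any given unit interval in $\{\sigma\le0\}$, with $C$ independent of the interval.

There are compactly supported cutoffs $\chi_k\to1$ on $\Delta$ with $\int(1+|x|^4)H(\nabla\chi_k,\nabla\chi_k)\rho\to0$. To get them, multiply a cutoff at $|x|\sim k$ by functions that are linear in $\log d_j$ for $k^{-2}\le d_j\le k^{-1}$. By \eqref{Hbound} the integral is $O(1/\log k)$. Now multiply \eqref{OU} by $\chi_k^2\zeta\rho$ and by $\chi_k^2\rho$ and integrate. The Cauchy--Schwarz inequality shows that $\cE(\zeta)$ is locally integrable in $\sigma$, and in the limit we get
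\[
\tfrac12\tfrac d{d\sigma}\Var(\zeta)=-(\cE-\Var)(\zeta).
\]

Linear functions are stationary solutions of \eqref{OU}. So they lie in the kernel of the nonnegative quadratic form $\cE-\Var$. It follows that $\nu(\sigma)=\min_a\Var(\zeta-\la x,a\ra)$ satisfies $\nu'=-2(\cE-\Var)(\zeta)\le0$. As $\nu$ is bounded for $\sigma\le0$, there are $\sigma_i\to-\infty$ with $(\cE-\Var)(\zeta(\cdot,\sigma_i))\to0$. By interior estimates, after we subtract affine functions and pass to a subsequence, $\zeta(\cdot,\sigma_i)$ converges in $C^\infty_{\rm loc}$ and in $L^2(\rho)$. By Fatou's lemma the limit has $\cE\le\Var$, so it is affine by Lemma~\ref{BLlemma}. Thus $\nu(\sigma_i)\to0$, and $\nu\equiv0$. This says that $D^2f=0$, and then $f_s=0$.
\end{proof}

\begin{lemma}\label{decay}
Let $v$ and $\tilde v$ be solutions with initial values of conical type. There is $\alpha>0$ such that, for large $T$ and $T\le T'\le2T$,
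\[
\|v^T-\tilde v^{T'}\|_r\le Cr^{1+\alpha}T^{-\alpha}\qquad(1\le r\le\delta T).
\]
\end{lemma}

\begin{proof}
Write $f=v^T-\tilde v^{T'}$. We claim that there is an integer $k\ge2$, independent of $T$ and $T'$, such that
\begin{equation}\label{claim}
\|f\|_r\le\tfrac12\sup_{1\le R\le k}R^{-1-1/k}\|f\|_{Rr}\qquad(k\le r\le\delta T/k).
\end{equation}
Granting this, the supremum of $r^{-1-1/k}\|f\|_r$ over $[k,\delta T]$ equals its supremum over $[\delta T/k,\delta T]$. By Lemma~\ref{scales} the latter is at most $CT^{-1/k}$. Since $\|f\|_r$ is nondecreasing in $r$, the lemma follows with $\alpha=1/k$.

Suppose that for every $k$ the claim fails for some $T$, $T'$ and $r$. By \eqref{chain} we can choose an affine $A$ so that $f_k(x,s)=(f-A)(rx,rs)/\|f\|_r$ satisfies
\[
\|f_k\|_1=1,\qquad\|f_k\|_R\le2R^{1+1/k},\qquad\sup_{U_R}|f_k|\le CR^{3/2}\qquad(1\le R\le k).
\]
The function $f_k$ is a multiple of the difference of two rescaled solutions. So it satisfies a linear equation $\partial_sf_k=\tr(a_kD^2f_k)$, with $a_k$ an average of inverse Hessians as in Lemma~\ref{comp}. By Lemma~\ref{tocone}, $a_k\to D^2v_c(x-s\gamma)^{-1}$ smoothly on compact subsets of $\cC$. Hence a subsequence of the $f_k$ converges there, and the limit is affine by Lemma~\ref{liouville}. Subtracting it, we may assume that $f_k\to0$ uniformly on compact subsets of $\cC$.

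It remains to exclude concentration at the boundary, where we have no upper bound for the Hessians. Let $d_j$ denote the rescaled defining functions. For $\eta>0$, $j\in J$ and $-2\le s\le0$ put
\[
b_j=\Big(\frac\eta\theta\Big)^{1/\Lambda}\exp\Big(-\frac{d_j}{\Lambda\theta}\Big),\qquad\theta=s+2+\eta .
\]
Since $\partial_sd_j=-1$, we have
\[
\partial_sb_j=\frac{d_j}{\Lambda\theta^2}\,b_j,\qquad\tr(aD^2b_j)=\frac{a(u_j,u_j)}{\Lambda^2\theta^2}\,b_j .
\]
So $b_j$ satisfies the differential inequality of Lemma~\ref{comp}, and so does $e^{C(s+2)}(1+|x|^2)$. At $s=-2$ we have $b_j\ge e^{-1}$ where $d_j\le\eta$. Fix $R\ge2$. For large $k$ the inequality
\[
|f_k|\le\eta+CR^{3/2}\sum_{j\in J}b_j+CR^{-1/2}e^{C(s+2)}(1+|x|^2)
\]
then holds on the parabolic boundary of $B_R\times[-2,0]$, with $C$ independent of $R$ and $\eta$. By Lemma~\ref{comp} it holds inside. On $U_1$ it gives
\[
1\le\eta+CR^{3/2}\eta^{1/\Lambda}+CR^{-1/2},
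\]
which is false if we take $R$ large and then $\eta$ small. This proves \eqref{claim}.
\end{proof}

We can now prove \eqref{theresult}.

\begin{theorem}\label{main}
Let $\gamma$ be a vertex of $Q$.
\begin{enumerate}
\item There is a smooth function $v_\infty$ of conical type on the interior of $P^\gamma$ which solves the Ricci-flat equation
\begin{equation}\label{CY}
\log\det D^2v_\infty+\partial_\gamma v_\infty=0 ,
\end{equation}
and any two such functions differ by an affine function. As $r\to\infty$, $rD^2v_\infty(rx)$ converges to $D^2v_c(x)$, smoothly on compact subsets of the interior of $C^\gamma$.
\item Let $v$ be the flow starting at any function $v_0$ of conical type on $\mathring P$. There are $\alpha>0$ and affine functions $A_t$ such that, for large $t$,
\[
|v(t\gamma+x,t)-A_t(x)-v_\infty(x)|\le C(1+|x|)^{1+\alpha}\,t^{-\alpha}
\]
at all interior points $x$ of $P^\gamma$ with $|x|<\delta t$. The convergence is smooth on compact subsets of the interior.
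\item If $v_0=\Gamma(\cdot,0)$, then $\nabla A_t=\big(\sum_{j=1}^Nu_j-\xi+o(1)\big)\log t$.
\end{enumerate}
\end{theorem}

\begin{proof}
Fix $n+1$ affinely independent points of $\mathring P\cap B_1$, and let $A_T$ agree with $v^T(\cdot,0)$ at these points. By Lemma~\ref{decay} with $\tilde v=v$, and by \eqref{chain},
\[
\sup_{U_r}|(v^T-A_T)-(v^{T'}-A_{T'})|\le Cr^{1+\alpha}T^{-\alpha}\qquad(T\le T'\le2T,\ 1\le r\le\delta T).
\]
Summing over dyadic times, we find that $v^T-A_T$ converges to a function $\bar v$, with the same bound for the error. By Lemmas~\ref{interior} and~\ref{scales} the convergence is smooth in the interior, $\bar v$ is a solution, and $\|\bar v+ns\log r\|_r\le Cr$ for $r\ge1$. So $v_\infty=\bar v(\cdot,0)$ is of conical type, and the estimate in (2) holds. By Lemma~\ref{decay} with $T'=T$, a change of $v_0$ changes $v_\infty$ only by an affine function.

Next we prove \eqref{CY}. Since $v^T(x,s)=v^{T+s}(x-s\gamma,0)$, the function
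\[
E(x,s)=\bar v(x,s)-v_\infty(x-s\gamma)
\]
is affine in $x$ for each fixed $s$. Let $\ell$ denote the left side of \eqref{CY}. By \eqref{flow}, $E_s=\ell(x-s\gamma)$. Hence $\ell$ is affine and $E=s\,\ell(x-s\gamma/2)$. But $E=O(r^{3/2})$ on $U_r$ by \eqref{chain}, so $\ell$ is constant. We make it zero by moving a fixed linear function from $A_T$ to $v_\infty$.

For uniqueness, let $f$ be a smooth solution of \eqref{CY} of conical type. Then $f(x-t\gamma)$ is the flow starting at $f$ for the polyhedron $P^\gamma$, and its limit is $f$. We have just seen that limits are independent of the initial value, up to affine functions. The last assertion of (1) follows from Lemmas~\ref{tocone} and~\ref{interior}, because $v^{T_i}-A_{T_i}-\bar v=o(r_i)$ on $U_{Rr_i}$ when $R$ is fixed and $T_i/r_i\to\infty$.

Finally let $v_0=\Gamma(\cdot,0)$, and let $x_T=\delta T\gamma/(2|\gamma|)$. By \eqref{top} and (2), on a ball of radius $cT$ about $x_T$ the convex function $v_\infty$ is within $CT$ of an affine function with slope $\log T\sum u_j-\nabla A_T$. Hence
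\[
\nabla v_\infty(x_T)=\log T\sum u_j-\nabla A_T+O(1).
\]
On the other hand, $r\frac d{dr}\nabla v_\infty(r\gamma)\to D^2v_c(\gamma)\gamma=\xi$ by (1) and \eqref{cone}. So $\nabla v_\infty(x_T)=(\xi+o(1))\log T$, and (3) follows.
\end{proof}

\section{The flow on the preimages of faces}

Theorem~\ref{main} gives smooth convergence of the metrics on the open orbit, and uniform convergence of the dual potentials up to all faces, singular or not. In this section we start from the quotient metric and obtain smooth convergence along the faces over which $K$ acts freely.

Call an open face of $P_t$ \emph{regular} if the vectors $u_j$ for which $d_j$ vanishes on it are part of a basis of $\Z_G$. The preimages of the regular faces form a smooth open subset $M^{\rm reg}_{P_t}$ of $M_{P_t}$. If the variety is smooth and no inequality is redundant, this is the whole variety. We define $M^{\rm reg}_{P^\gamma}$ in the same way.

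\begin{lemma}\label{extra}
Let $v_0=\Gamma(\cdot,0)$ and $\kappa=\max|u_j|$. Then for $t>0$ we have $H(u_j,u_j)\le d_j$ and
\begin{equation}\label{lip}
|\nabla(v-\Gamma)|+\kappa\,(v-\Gamma)_t\le C(1+|x|+t).
\end{equation}
Moreover, if $(x,t)$ and $(x_1,t_1)$ lie in $\cP$ and $0<t_1<t$, then at $(x,t)$
\begin{equation}\label{onesided}
(t-t_1)v_t+\la x-x_1,\nabla v\ra-v\ge-v(x_1,t_1)-C(t-t_1).
\end{equation}
\end{lemma}

\begin{proof}
For this initial value we may take $\Lambda=1$ and $\vartheta_\eps=0$ in \eqref{data}. Then $H_j\le h_j$, which gives the first assertion in the limit. We prove the other two for $v^\eps$, with constants independent of $\eps$. The maximum principle applies on $\R^n$ because, for fixed $\eps$, the coefficients of $L$ are bounded and the functions involved grow at most quadratically.

Let $X=\partial_e-\kappa\partial_t$ with $|e|\le1$. Using $\Box Xv^\eps=Xp$ we compute
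\[
\Box X(v^\eps-\Gamma_\eps)=\sum_j\big(\la e,u_j\ra+\kappa\big)\frac{h_j'}{h_j}\Big(1-\frac{H_j}{h_j}\Big)\ge0 .
\]
At $t=0$,
\[
X(v^\eps-\Gamma_\eps)=2\eps\, e\cdot x-\kappa\log\Big(\prod h_j\cdot\det(D^2\Gamma_\eps+2\eps)\Big)\ge-C(1+|x|).
\]
As $H\le C(1+|x|)$, we have $L\sqrt{1+|x|^2}\le C$. Hence $X(v^\eps-\Gamma_\eps)\ge-C(1+|x|+t)$, which gives \eqref{lip}.

Let $Y$ be the left side of \eqref{onesided} for $v^\eps$. By convexity $Y\ge-v^\eps(x_1,t_1)$ at $t=t_1$. Also
\[
\Box Y=\sum_jq'(d_j)\big(d_j-d_j(x_1,t_1)\big)-n\ge-2N-n,
\]
since $q'<0$ and $sq'(s)=-\eps s/h^2\ge-2$. This gives \eqref{onesided}.
\end{proof}

Subtracting $A_t$ from the dual potential replaces $\varphi(y)$ by $\varphi(y+\nabla A_t)$. Let $a_t\in G^\C$ be the element which acts by this translation, and let $\omega_\infty$ be the K\"ahler form with dual potential $v_\infty$.

\begin{theorem}\label{smooth}
Let $\omega(t)$ be the flow starting at the quotient metric.
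\begin{enumerate}
\item For $t>0$, $\omega(t)$ extends to a smooth K\"ahler--Ricci flow on $M^{\rm reg}_{P_t}$.
\item The form $\omega_\infty$ extends to a Ricci-flat K\"ahler metric on $M^{\rm reg}_{P^\gamma}$, and $a_t^*\omega(t)\to\omega_\infty$ smoothly on compact subsets of $M^{\rm reg}_{P^\gamma}$.
\item If all faces of $P_t$ are regular, $\omega(t)$ is complete. If all faces of $P^\gamma$ are regular, $\omega_\infty$ is complete and has Euclidean volume growth.
\end{enumerate}
\end{theorem}

\begin{proof}
Consider a regular face, cut out by $d_1=\dots=d_k=0$, say. It persists for nearby $t$, and we choose a point $x_0$ on it that depends continuously on $t$. Take a basis of $\Z_G$ beginning with $u_1,\dots,u_k$. The corresponding coordinates $z$ give a chart $\C^k\times(\C^\times)^{n-k}$. Let $z$ range over the points of the open orbit in a compact subset of this chart. Then $y_i\le C$ for $i\le k$ and $|y_i|\le C$ for $i>k$. So $x=\nabla\varphi(y)$ satisfies $\la x_0-x,y\ra\ge-C(1+|x|)$. The convexity of $v-\Gamma/\Lambda$ gives
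\[
\la x_0-x,y\ra\le C-v(x)+\Lambda^{-1}\sum_{j>k}d_j(x_0)\log d_j(x).
\]
In view of \eqref{super}, $x$ stays in a set of the form
\begin{equation}\label{star}
|x|\le C,\qquad d_j\ge c\quad(j>k).
\end{equation}

On this set $D^2\Gamma$ is comparable to $\operatorname{diag}(1/d_1,\dots,1/d_k,1,\dots,1)$. So $(v-\Gamma)_t=\log(\prod d_j\cdot\det D^2v)$ is bounded below, by \eqref{adm}. Then \eqref{lip} shows that
\begin{equation}\label{lip2}
|\nabla(v-\Gamma)|+|(v-\Gamma)_t|\le C .
\end{equation}
The first bound says that $|z_i|^2$ is comparable to $d_i$ for $i\le k$. The second, with \eqref{adm}, says that $D^2v$ is comparable to $D^2\Gamma$. Therefore the function
\[
\Phi=\varphi-\sum_{i\le k}\lambda_iy_i-t\sum_{i\le n}y_i
\]
is bounded, its complex Hessian $\Phi_{i\bar j}=\varphi_{ij}/(z_i\bar z_j)$ is comparable to the identity, and $\Phi_t=\log\det(\Phi_{i\bar j})$.

Both $\Phi$ and $C|z|^2-\Phi$ are bounded and plurisubharmonic off the coordinate hyperplanes, so they extend across them. Thus $\Phi$ has bounded Laplacian and bounded time derivative, and is a strong solution of the equation. On matrices comparable to the identity, $\log\det$ is the infimum of a uniformly elliptic family of affine functions (compare \cite{WY}). The Evans--Krylov theorem for viscosity solutions \cite{WL} and the Schauder estimates show that $\Phi$ is smooth, with bounds depending only on the constants above. This proves (1).

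For (2) we apply the same argument to $v^T-A_T$ for $-1\le s\le0$, with $\Gamma_J=\sum_{j\in J}g(d_j)$ in place of $\Gamma$. Put $W=v^T-A_T-\Gamma_J$. By Lemma~\ref{scales} and \eqref{chain}, $|W|\le C(1+|x|^2)$ for $|x|<\delta T$ and $-2\le s\le0$. So the constants in \eqref{super} and \eqref{star} are independent of $T$. It remains to prove \eqref{lip2} for $W$, uniformly in $T$.

Since $H(u_j,u_j)\le d_j$, we have $\Box\log d_j\le0$. Hence $W_s=v^T_s+\sum_{j\in J}\log d_j$ satisfies $\Box W_s\le0$. Also $\Box W\ge W_s-n$. Therefore
\[
Y=(s+2)W_s-W-ns
\]
satisfies $\Box Y\le0$. On $B_{\delta T/2}\times[-2,0]$ we have $W_s\le CT$ by \eqref{lip}. So $Y$ is bounded above, and $Y\le C(1+|x|^2)$ on the parabolic boundary. Apply the maximum principle to $Y+\eps\sum_{j\in J}\log d_j$ and let $\eps\to0$. We get $Y\le Ce^{C(s+2)}(1+|x|^2)$. In particular $W_s\le C$ on the set \eqref{star} for $-1\le s\le0$.

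Next, \eqref{onesided} with $(x_1,t_1)=(x-\gamma,t-1)$ gives $W_s+\partial_\gamma W\ge-C$, and so $\partial_\gamma W\ge-C$. For $i\le k$ the function $v^T-A_T-g(d_i)$ is convex and bounded, which gives $\partial_iW\le C$. For $i>k$ convexity gives $|\partial_iW|\le C$. The first $k$ coordinates of $\gamma$ equal $1$, so all the $\partial_iW$ are bounded. The lower bound for $W_s$ follows from \eqref{adm} as before. Thus the forms $a_t^*\omega(t)$ are uniformly positive and bounded in $C^\infty$ on compact subsets of the chart. They converge on the open orbit by Theorem~\ref{main}, and (2) follows.

Under the hypotheses of (3) the moment map is proper, by the comparison of $|z_i|^2$ with $d_i$. The bound $H\le C(1+|x|)$ says that $\sqrt{1+|x|}$ is Lipschitz, so the metrics are complete. By Theorem~\ref{main}\,(1), the preimage of the ball of radius $cr$ about $r\gamma$ lies within $\omega_\infty$-distance $C\sqrt r$ of a fixed point. Its volume is a constant times $r^n$. This proves (3).
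\end{proof}

\begin{remark}
Suppose that $M_P$ is smooth and no inequality is redundant. Then any invariant K\"ahler--Ricci flow of bounded curvature that starts at the quotient metric coincides with ours. Indeed, such a flow is uniformly equivalent to $\omega(0)$ on compact time intervals. The function $d_j$ vanishes on the $j$-th divisor, so $d_j=\int_{-\infty}^0D^2\varphi(y+su_j)(u_j,u_j)\,ds$ stays comparable to its initial value. Thus \eqref{adm} holds, and the uniqueness in Theorem~\ref{exist} applies.
\end{remark}

\subsection{Two examples}

\begin{example}
For the resolved conifold $n=3$, $N=4$ and $u_1+u_2=u_3+u_4$, and $\beta=d_1+d_2-d_3-d_4$ is a positive constant. With the $d_j$ taken at $t=0$, the function
\[
\Gamma-g(d_1+d_2)+\tfrac12\,g(d_1+d_2+\beta/2)
\]
solves \eqref{CY} after a linear function is added, and its Hessian is comparable to $D^2\Gamma$. It is the dual potential of the metric of Candelas and de la Ossa. By Theorems~\ref{main} and~\ref{smooth} the quotient metric flows to this metric modulo $G^\C$, as the computations of \cite{CSSTY} suggested. Here $\xi=\frac34\sum u_j$, so $\nabla A_t\sim\frac14\log t\sum u_j$. In particular the automorphisms $a_t$ cannot be omitted.
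\end{example}

\begin{example}
Let $M_P$ be the minimal resolution of a cyclic quotient of $\C^2$. The vertices of $Q$ correspond to the maximal straight segments of the broken line through $u_1,\dots,u_N$. A segment with $l$ of the $u_j$ in its interior corresponds to a maximal chain of $l$ curves of self-intersection $-2$. The limit at that vertex is a complete Ricci-flat metric on the minimal resolution of the $A_l$ singularity, and is flat $\C^2$ if $l=0$. Since $H\le C(1+|x|)$, these spaces are at distance at least $c\sqrt t$ from one another. This is the decay described in \cite{APS}.
\end{example}

\end{document}
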